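\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\length}{\mathcal{Z}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Nodal lines of arbitrary eigenfunctions]
{On the distribution of the nodal lines of arbitrary eigenfunctions on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We ask how far the nodal line of an individual Laplace eigenfunction on a
surface can depart from that of a random spherical harmonic. We prove Yau's
lower bound with the optimal constant: on every closed surface, the nodal
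length per unit area is at least $\sqrt{E}/\pi-O(1/\sqrt{E})$, where $E$ is
the eigenvalue. This is $90\%$ of the random value, and the extremal
functions are plane waves. On a real analytic surface of negative curvature,
every limit of the normalized nodal measures has a density between $1/\pi$
and $1/2$.

We also establish a dichotomy for the limits of eigenfunctions at the scale
of the wavelength. It implies that Pleijel's constant $0.691\ldots$ may be
replaced by $0.415\ldots$ for nonsingular eigenfunctions satisfying Yau's
upper bound. In particular, Polterovich's conjecture holds for generic planar
domains.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian surface, and let $f$ be a real
eigenfunction,
\[
\Delta f+Ef=0,\qquad E>0.
\]
Its {\em nodal line} is $Z_f=f^{-1}(0)$, and its {\em nodal domains} are the
components of $M\setminus Z_f$. Yau conjectured that the length $\length(f)$
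of $Z_f$ is of order $\sqrt{E}$. The lower bound is due to Br\"uning and
Gromes~\cite{BG} for planar domains and to Br\"uning~\cite{Br} for surfaces;
Logunov~\cite{Lo} proved it in all dimensions. The upper bound was obtained by
Donnelly and Fefferman~\cite{DF} for real analytic metrics, and for smooth
surfaces in the recent preprint~\cite{OAI}. With the order of magnitude
settled, one would like to know how much length there is, how it is spread
over $M$, and into how many pieces it falls.

\subsection{Random model}

These questions have precise answers for random eigenfunctions. For a Gaussian
spherical harmonic on $M=\mathcal{S}^2$, B\'erard~\cite{Be} found that
\begin{equation}\label{eq:mean}
\E\length(f)=\frac{1}{2\sqrt2}\,|M|\sqrt{E},
\qquad \frac1{2\sqrt2}=0.353\ldots,
\end{equation}
where $|M|$ is the area. Wigman's estimates for the variance~\cite{W1,W2} show
that $\length$ is tightly concentrated. Berry's random wave
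conjecture~\cite{Berry} predicts that individual eigenfunctions on a chaotic
surface obey the law \eqref{eq:mean} in every open set.

The constants known for individual eigenfunctions are far from
\eqref{eq:mean}. Let $j_0=2.4048\ldots$ be the first zero of the Bessel
function $J_0$. The lower bound holds asymptotically with the constant
$1/(2j_0)=0.207\ldots$ for planar domains~\cite{BG} and for the sphere
(Gichev~\cite{Gi}). On a general surface, Savo~\cite{Sa} obtained $1/11$. The
constant in the upper bound of~\cite{DF} depends on the metric.

\subsection{The number of nodal domains}

Let $f_k$ be an eigenfunction belonging to the $k$th eigenvalue $E_k$, and let
$N(f_k)$ be the number of its nodal domains. For random spherical harmonics,
Nazarov and Sodin~\cite{NS} showed that $N(f_k)/k$ concentrates at a positive
constant. For arbitrary eigenfunctions, Pleijel's theorem~\cite{Pl,BM} states
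that
\[
\limsup_{k\to\infty}\frac{N(f_k)}{k}\le\frac{4}{j_0^2}=0.691\ldots.
\]
Bourgain~\cite{Bo} lowered the planar constant by about $3\cdot10^{-9}$; see
also Steinerberger~\cite{St}. Polterovich~\cite{Po} conjectured that for planar
domains it may be replaced by $2/\pi=0.636\ldots$, the value for rectangles.

\subsection{Statement of the main results}

Let $K$ be the Gaussian curvature and $K^{\pm}=\max(\pm K,0)$. We write
$\length(f;U)$ for the length of $Z_f\cap U$. A {\em plane wave} is a function
$c\cos(\xi\cdot x+\theta)$ on $\R^2$.

\begin{theorem}\label{thm:lower}
Let $M$ be a closed surface.
\begin{enumerate}
\item Every eigenfunction with $E>0$ satisfies
\begin{equation}\label{eq:lower}
\length(f)\ge\frac{1}{\pi}\,|M|\sqrt{E}
-\frac{\pi^2-4}{8\pi\sqrt{E}}\int_M K^- .
\end{equation}
Equality holds if and only if $M$ is flat and $f$ lifts to a plane wave.
\item For every sequence of eigenfunctions $f_j$ with $E_j\to\infty$ and every
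open $U\subseteq M$,
\[
\liminf_{j\to\infty}\frac{\length(f_j;U)}{\sqrt{E_j}}\ge\frac{|U|}{\pi}.
\]
\end{enumerate}
\end{theorem}

The ratio of $1/\pi$ to the constant in \eqref{eq:mean} is
$2\sqrt2/\pi=0.900\ldots$. Thus, at high energy, no eigenfunction on any surface
has less than nine tenths of the random length in a given open set. A sequence
that attains the constant $1/\pi$ asymptotically looks like a single plane wave
near almost every point (proposition~\ref{prop:rigid}).

\begin{corollary}\label{cor:sphere}
Every nonzero spherical harmonic of degree $n\ge1$ on $\mathcal{S}^2$ has
$\length(f)>4\sqrt{n(n+1)}$. The infimum of $\length$ in degree $n$ is
$4n+O(1)$.
\end{corollary}

Since the maximum is $2\pi n$~\cite{Gi}, this locates both ends of the
distribution studied in~\cite{W1}. Our second result supplies a universal upper
bound, and with it Berry's law up to a factor between $0.9$ and $\sqrt2$.

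\begin{theorem}\label{thm:upper}
Let $M$ be closed and real analytic. Let $f_j$ be $L^2$-normalized
eigenfunctions with $E_j\to\infty$, such that for every nonempty open $U$
\begin{equation}\label{eq:nonconc}
\sup_U|f_j|\ge e^{-o(\sqrt{E_j})}.
\end{equation}
Then the measures $\length(f_j;\cdot)/\sqrt{E_j}$ have bounded mass, and each
of their weak limits has a density, with respect to area, with values in
$[1/\pi,\,1/2]$. If $K<0$, this holds for every sequence of eigenfunctions
with $E_j\to\infty$.
\end{theorem}

In our last result $M$ may also be a bounded planar domain with smooth
boundary and Dirichlet conditions; $Z_f$ is then the zero set in the interior.
We call $f$ {\em nonsingular} if $\nabla f\ne0$ on $Z_f$.

\begin{theorem}\label{thm:count}
Let $k\to\infty$ along a sequence for which
\begin{equation}\label{eq:yau}
\length(f_k)=O(\sqrt{E_k}).
\end{equation}
\begin{enumerate}
\item If $M$ is closed, the number of connected components of $Z_{f_k}$ is at
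most $(1/j_0+o(1))k$.
\item If $M$ is closed or planar and the $f_k$ are nonsingular, then
\[
\limsup\frac{N(f_k)}{k}\le\frac1{j_0}=0.415\ldots.
\]
\end{enumerate}
\end{theorem}

The bound \eqref{eq:yau} holds for all eigenfunctions of closed analytic
surfaces~\cite{DF}, of planar domains with $C^1$ boundary~\cite{LMNN}, and,
by~\cite{OAI}, of closed smooth surfaces. Uhlenbeck~\cite{Uh} proved that all
eigenfunctions are nonsingular for a residual set of domains, and for a
residual set of metrics. We therefore obtain the following.

\begin{corollary}\label{cor:generic}
For a generic smooth bounded planar domain,
$\limsup N(f_k)/k\le 1/j_0<2/\pi$. In particular, Polterovich's conjecture holds
for such domains. The same bound holds for a generic smooth metric on a closed
surface.
\end{corollary}

The last sentence is the only statement of this paper that relies on the
preprint~\cite{OAI}.

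\begin{remark}
Of our three constants, only $1/\pi$ is shown to be optimal. Let
$\xi_1,\xi_2,\xi_3$ have equal lengths and sum zero. On a hexagonal torus, the
nodal line of $\sum\sin(\xi_i\cdot x)$ consists of three families of lines and
has density $3/(2\pi)=0.477\ldots$, so the $1/2$ in theorem~\ref{thm:upper} is
within $5\%$ of the best constant. The function $\sum\cos(\xi_i\cdot x)$ shows
that $1/j_0$ cannot be lowered below $\sqrt3/(2\pi)=0.275\ldots$.
\end{remark}

\begin{remark}
We do not settle Polterovich's conjecture for singular eigenfunctions. On a
closed surface, let $S(f)=\sum(m_p-1)$, where $m_p$ is the order of vanishing at
the singular point $p$. By Euler's formula, $N(f)$ exceeds the number of
components of $Z_f$ by at most $S(f)+1$. So, under \eqref{eq:yau}, the bound
$2/\pi$ can fail only along eigenfunctions with $S(f_k)>0.22\,k$.
\end{remark}

\subsection{On the proofs of the main results}

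Theorem~\ref{thm:lower} rests on the method of parallel curves. P\'olya~\cite{Pol}
used it to bound the first eigenvalue of a convex domain in terms of perimeter
and area. His inequality fails for domains with holes, and nodal domains may
have many. As in~\cite{BG,Sa}, we add the estimates over all nodal domains, so
that their Euler characteristics compensate one another. What is new is that
we use a single test function of P\'olya's type on the whole surface and follow
the parallels for only a quarter of a wavelength. No nodal domain closes up
within that distance, so the compensation loses nothing.

Theorem~\ref{thm:upper} combines Jensen's formula on complexified geodesics,
in the spirit of~\cite{DF,Ze1}, with the lower bound on the mass of
eigenfunctions of Dyatlov, Jin and Nonnenmacher~\cite{DJ,DJN}.

The idea behind theorem~\ref{thm:count} is to replace Pleijel's count of area
by a count of length. A closed nodal curve has length at least about
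$2\pi j_0/\sqrt{E}$, so a nodal density of at most $1/2$ leaves room for only
$k/j_0$ disjoint curves. The difficulty is that the density can be larger than
$1/2$ where the eigenfunction is exponentially small. We show that such regions
contain almost no small closed curves. For this we magnify $f$ around a random
point, as in~\cite{Bo2,In,ABL}, but we normalize each magnification separately,
so that regions of small amplitude remain visible. The limit is a random wave
that is stationary up to a scalar factor. The ergodic theorem assigns to it a
growth vector $a\in\R^2$. If $a=0$, its nodal density is at most $1/2$. If
$a\ne0$, its nodal line is a union of parallel straight lines
(theorem~\ref{thm:dich}).

\subsection{Some conventions}
We write $\lambda=\sqrt{E}$, and $B(x,r)$ for a disc, with $B_r=B(0,r)$ in
$\R^2$. Integrals over $M$ are taken with respect to area, and $\len$ or $d\ell$
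denotes length. The constant $C$ may change from line to line. We use freely the
local structure of nodal lines~\cite{Ch}: singular points are isolated, and at
each of them $m_p\ge2$ smooth curves cross at equal angles. In particular, $f$
changes sign across every nodal arc.

\subsection{Plan of the paper}
Theorem~\ref{thm:lower} and corollary~\ref{cor:sphere} are proved in
section~\ref{sec:lower}, and theorem~\ref{thm:upper} in section~\ref{sec:upper}.
Section~\ref{sec:limits} studies the local limits, and section~\ref{sec:count}
applies them to theorem~\ref{thm:count}. Appendix~\ref{sec:app} contains an
estimate for the analytic continuation of a wave of exponential growth.

\section{The lower bound for the length}\label{sec:lower}

\subsection{Parallel curves}

Let $D$ be a connected open subset of $M$, whose nonempty boundary consists of
finitely many smooth arcs meeting at positive angles, each with $D$ on one side
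only. Put
\[
L_D=\len(\partial D),\qquad \rho_D=\dist(\cdot,\partial D),\qquad
\alpha_D=2\pi\chi(D)-\int_DK^+ .
\]
Note that $\alpha_D\le2\pi$, and that $\alpha_D>0$ only if $D$ is a topological
disc. We need the following form of the Fiala--Hartman inequality.

\begin{lemma}\label{lem:parallel}
For every continuous $g\ge0$ of compact support,
\begin{equation}\label{eq:parallel}
\int_Dg(\rho_D)\le\int_0^\infty g(t)\,(L_D-\alpha_Dt)_+\,dt .
\end{equation}
If $\alpha_D>0$, then $L_D^2\ge2\alpha_D|D|$.
\end{lemma}

\begin{proof}
Assume first that $\partial D$ is smooth, and let $D_s=\{\rho_D>s\}$. The
theorem of Fiala and Hartman (\cite{Fi,Ha}; see \cite[chapter 4]{SST}) states
that for almost every $t<\max\rho_D$ the parallel $\{\rho_D=t\}$ is piecewise
smooth and has length at most
\[
L_D-\int_0^t\Big(2\pi\chi(D_s)-\int_{D_s}K\Big)ds .
\]
Each component of the collar $\{\rho_D\le s\}$ has a boundary circle on
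$\partial D$ and another on $\partial D_s$, so its Euler characteristic is
nonpositive. Hence $\chi(D_s)\ge\chi(D)$, and the length is at most
$L_D-\alpha_Dt$. The coarea formula gives \eqref{eq:parallel}.

In general, exhaust $D$ by smooth subdomains of the same topological type whose
perimeters tend to $L_D$, and pass to the limit. The last assertion follows by
letting $g$ increase to $1$.
\end{proof}

From now on let
\[
T=\frac{\pi}{2\lambda},\qquad
g(t)=2\cos^2(\lambda t)\,\mathbf{1}_{[0,T]}(t),
\]
so that
\begin{equation}\label{eq:moments}
\int_0^T g(t)\,dt=\frac{\pi}{2\lambda},\qquad
\int_0^T t\,g(t)\,dt=\frac{\pi^2-4}{8\lambda^2}.
\end{equation}

\begin{lemma}\label{lem:rayleigh}
If $D$ is contained in a nodal domain of $f$, then $|D|\le\int_Dg(\rho_D)$.
\end{lemma}

\begin{proof}
The first Dirichlet eigenvalue of $D$ is at least $\lambda^2$. The function
$\varphi=\sin(\lambda\min(\rho_D,T))$ lies in $H^1_0(D)$, and $|\nabla\rho_D|=1$
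almost everywhere. Therefore
\begin{equation}\label{eq:defect}
0\le\int_D\big(\lambda^{-2}|\nabla\varphi|^2-\varphi^2\big)
=\int_Dg(\rho_D)-|D| . \qedhere
\end{equation}
\end{proof}

\subsection{The perimeter of a nodal domain}

The next lemma allows us to remove the positive part in \eqref{eq:parallel}.
This is what permits cancellation between different domains.

\begin{lemma}\label{lem:perimeter}
If $D$ is a nodal domain, then $L_D-\alpha_Dt\ge0$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
We may assume that $\alpha=\alpha_D>0$, so that $D$ is a disc, and that $f>0$ in
$D$ with $\max_Df=1$. Let $s\in(0,1)$ be a regular value, let
$\Omega_s=D\cap\{f>s\}$, and let $\mu(s)=|\Omega_s|$. Since $f$ is superharmonic
in $D$, the minimum principle shows that every component $D'$ of $\Omega_s$ is a
disc. Hence $\alpha_{D'}\ge\alpha$, and lemma~\ref{lem:parallel} gives
$\len(\partial\Omega_s)^2\ge2\alpha\mu(s)$. On the other hand,
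\[
\len(\partial\Omega_s)^2
\le\int_{\partial\Omega_s}|\nabla f|\,d\ell
\int_{\partial\Omega_s}\frac{d\ell}{|\nabla f|}
=-\mu'(s)\,\lambda^2\int_{\Omega_s}f\le-\lambda^2\mu'(s)\mu(s).
\]
Thus $-\mu'\ge2\alpha/\lambda^2$ almost everywhere, and
$|D|\ge2\alpha/\lambda^2$. By lemma~\ref{lem:parallel} again,
$L_D\ge2\alpha/\lambda>\alpha T$.
\end{proof}

The case of equality will be decided by the following observation.

\begin{lemma}\label{lem:equal}
Suppose that $\sin(\lambda\min(\rho_D,T))$ is a constant multiple of $f$ on a
nodal domain $D$. Then $K=0$ on $D$, and on some open subset of $D$ the function
$f$ is a plane wave in Euclidean coordinates.
\end{lemma}

\begin{proof}
As $f$ is not constant on any open set, $\{\rho_D<T\}$ is dense in $D$. On this
set $\rho_D$ is smooth, being a smooth function of $f$. The equation
$\Delta f=-\lambda^2f$ and $|\nabla\rho_D|=1$ give $\Delta\rho_D=0$. The Hessian
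of $\rho_D$ annihilates $\nabla\rho_D$ and has zero trace, so it vanishes. By
Bochner's formula $K=0$, and $\rho_D$ is a Euclidean coordinate.
\end{proof}

\subsection{Concluding the proof of theorem \ref{thm:lower}}

\begin{proof}[Proof of part (1)]
The nodal line is a union of circles and of a finite graph with all degrees at
least $4$, so $\chi(Z_f)\le0$. Summing over the nodal domains, we have
$\sum\chi(D)=\chi(M)-\chi(Z_f)\ge\chi(M)$. By the Gauss--Bonnet theorem,
\[
\sum_D\alpha_D\ge\int_MK-\int_MK^+=-\int_MK^- .
\]
Also $\sum L_D=2\length(f)$. Lemmas \ref{lem:rayleigh}, \ref{lem:parallel}
and~\ref{lem:perimeter} and the integrals \eqref{eq:moments} now give
\begin{equation}\label{eq:chain}
\begin{split}
|M|\le\sum_D\int_Dg(\rho_D)
&\le\int_0^Tg(t)\Big(2\length(f)+t\int_MK^-\Big)dt\\
&=\frac{\pi\length(f)}{\lambda}+\frac{\pi^2-4}{8\lambda^2}\int_MK^- ,
\end{split}
\end{equation}
which is \eqref{eq:lower}.

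If equality holds, then \eqref{eq:defect} is an equality in every nodal domain.
So $\varphi$ is a first Dirichlet eigenfunction there, that is, a multiple of
$f$. By lemma~\ref{lem:equal}, $M$ is flat, and by analyticity $f$ lifts to a
plane wave. Conversely, the nodal lines of a plane wave are parallel and
$\pi/\lambda$ apart, so $\length(f)=\lambda|M|/\pi$.
\end{proof}

\begin{proof}[Proof of part (2)]
Fix $\epsilon>0$. Choose a nonnegative $\eta\in C_c^\infty(U)$ that vanishes
somewhere on $M$, and a compact interval $I\subset(0,\infty)$ of regular values
of $\eta$, such that $|\{\eta>s\}|\ge|U|-\epsilon$ for $s\in I$. The constants
below depend on $\eta$ and $I$, but not on $f=f_j$. Write
$\length_U=\length(f;U)$.

By the coarea formula and Sard's theorem on $Z_f$, there is $s\in I$ with the
following properties. The boundary of $V=\{\eta>s\}$ avoids the singular points
of $f$, and it meets $Z_f$ transversally at $p\le C\length_U$ points.

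Let $D$ run over the components of $V\setminus Z_f$. The graph
$\Gamma=Z_f\cap\overline V$ has $p$ vertices of degree one, so
$\chi(\Gamma)\le p/2$. Therefore
$\sum\chi(D)=\chi(V)-\chi(\Gamma)+p\ge\chi(V)$, and
\[
\sum_D\alpha_D\ge-C,\qquad \sum_DL_D\le2\length_U+C .
\]
At most $p+C$ of the sets $D$ touch $\partial V$. For these we use
$(L_D-\alpha_Dt)_+\le L_D-\alpha_Dt+2\pi t$, which holds as $\alpha_D\le2\pi$.
The others are nodal domains, and lemma~\ref{lem:perimeter} applies to them.
Summing as in \eqref{eq:chain}, we obtain
\[
|U|-\epsilon\le\frac{\pi\length_U}{\lambda}+\frac{C}{\lambda}
+\frac{C(1+\length_U)}{\lambda^2}.
\]
It remains to let $\lambda\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:sphere}]
The inequality is \eqref{eq:lower} with $|M|=4\pi$, $K=1$ and $E=n(n+1)$. The
zonal harmonic $P_n(\cos\theta)$ vanishes on $n$ parallels of colatitudes
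$\theta_i=i\pi/(n+\frac12)+O(1/n)$, by \cite[theorem 6.21.2]{Sz}. Their total
length is $2\pi\sum\sin\theta_i=4n+O(1)$.
\end{proof}

\section{The upper bound for the length}\label{sec:upper}

In this section $M$ is closed and real analytic, and $\|f\|_2=1$. We use the
continuation of eigenfunctions to a Grauert tube (see \cite{Ze1,Ze2}) in the
following form. There are $\tau_0>0$ and $C$ such that, for every unit speed
geodesic $\gamma$, the function $f\circ\gamma$ extends holomorphically to the
strip $|\operatorname{Im}\zeta|\le\tau_0$, and
\begin{equation}\label{eq:tube}
\log|f(\gamma(\zeta))|\le\lambda|\operatorname{Im}\zeta|+C\log\lambda
\qquad(\lambda\ge2).
\end{equation}
The bound for $|\operatorname{Im}\zeta|=\tau_0$ is the cited one. The
intermediate values follow from the three lines theorem and the polynomial bound
for $\|f\|_\infty$.

\begin{lemma}\label{lem:logint}
Under \eqref{eq:nonconc}, one has $\int_M\big|\log|f_j|\big|=o(\lambda_j)$.
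\end{lemma}

\begin{proof}
Fix a small $r>0$. By \eqref{eq:nonconc}, $M$ is covered by $O(r^{-2})$ discs
$B(x_i,r)$ whose centres satisfy $|f(x_i)|\ge e^{-o(\lambda)}$. For a geodesic
with $\gamma(0)=x_i$, put
\[
w(\zeta)=\log|f(\gamma(\zeta))|-2\lambda r-C\log\lambda .
\]
This function is subharmonic and nonpositive for $|\zeta|\le2r$, and
$|w(0)|\le2\lambda r+o(\lambda)$. The Riesz representation and Harnack's
inequality give $\int_{-r}^r|w(t)|\,dt\le Cr|w(0)|$. Integrating in polar
coordinates, we find that $\big|\log|f|\big|$ has integral at most
$Cr^2(\lambda r+o(\lambda))$ over $B(x_i,r)$. So the integral over $M$ is at most
$C\lambda r+o(\lambda)$, where $r$ is arbitrarily small.
\end{proof}

\begin{proof}[Concluding the proof of theorem \ref{thm:upper}]
Fix $0<r<\tau_0$, and let $\gamma$ be a geodesic issuing from a point $x$ with
$f(x)\ne0$. The mean of $|\operatorname{Im}\zeta|$ on the circle $|\zeta|=r$ is
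$2r/\pi$. Hence Jensen's formula and \eqref{eq:tube} give
\begin{equation}\label{eq:jensen}
\sum_{t\in\R:\ f(\gamma(t))=0}\log^+\frac{r}{|t|}
\le\frac{2\lambda r}{\pi}+C\log\lambda-\log|f(x)| .
\end{equation}
Let $\psi\ge0$ be continuous, with modulus of continuity $\omega$. We multiply
\eqref{eq:jensen} by $\psi(x)$, average over the initial direction of $\gamma$,
and integrate in $x$.

On the left we use $\psi(x)\ge(\psi(\gamma(t))-\omega(r))_+$ and Santal\'o's
formula. Since $|\cos\theta|$ has mean $2/\pi$ and
$\int_\R\log^+(r/|t|)\,dt=2r$, the result is at least
$\frac{4r}{\pi}\int_{Z_f}(\psi-\omega(r))_+\,d\ell$. On the right we use
lemma~\ref{lem:logint}. Thus
\[
\int_{Z_f}(\psi-\omega(r))_+\,d\ell\le\frac{\lambda}{2}\int_M\psi+o(\lambda).
\]
The choice $\psi=1$ shows that the masses are bounded. Letting $r\to0$, we see
that every weak limit is at most one half of the area measure. By part (2) of
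theorem~\ref{thm:lower}, applied to open sets whose boundary has zero area, it
is at least $1/\pi$ times the area measure.

Finally, let $K<0$. Then the geodesic flow is Anosov, and the theorem of Dyatlov,
Jin and Nonnenmacher~\cite{DJN} gives $\|f\|_{L^2(U)}\ge c(U)>0$ for all
normalized eigenfunctions and all nonempty open $U$. (If $M$ is not orientable,
pass to its double cover.) So \eqref{eq:nonconc} holds.
\end{proof}

\section{Local limits}\label{sec:limits}

In this section $M$ is closed or planar, and $f_j$ is a sequence of
eigenfunctions with $\lambda_j\to\infty$ and $\length(f_j)=O(\lambda_j)$.

\subsection{Construction of the limits}

Compactness will come from the following result, which goes back to Nazarov,
Polterovich and Sodin~\cite{NPS}.

\begin{lemma}[Roy-Fortin {\cite[section 3]{RF}}]\label{lem:RF}
There are absolute constants $\epsilon_0,C>0$ and $0<\rho_-<\rho_+<1$ with the
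following property. If $F\not\equiv0$ solves $\Delta F+qF=0$ on the closed unit
disc, where $q$ is smooth and $|q|<\epsilon_0$, then
\[
\log\frac{\sup_{B_{\rho_+}}|F|}{\sup_{B_{\rho_-}}|F|}
\le C\big(1+\#(Z_F\cap\partial B_1)\big).
\]
\end{lemma}

Fix $r_0,\sigma_0>0$ so small that $r_0^2e^{2\sigma_0}<\epsilon_0$ and
\[
r_1:=\rho_-r_0e^{\sigma_0}<r_2:=\rho_+r_0e^{-\sigma_0}.
\]
We call $Q$ an {\em admissible disc} if it is a closed coordinate disc in an
interior chart in which the metric is $e^{2\sigma}|dx|^2$ with
$|\sigma|\le\sigma_0$. Every interior point is the centre of arbitrarily small
admissible discs.

Let $X$ be a random point of $Q$, distributed according to area. Define the
{\em magnification}
\[
F_j(v)=c\,f_j\big(X+e^{-\sigma(X)}v/\lambda_j\big),
\]
where $c>0$ is chosen so that $\sup_{B_{r_1}}|F_j|=1$. It is defined on discs
exhausting $\R^2$. It solves $\Delta F_j+q_jF_j=0$, where $q_j\to1$ with all
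derivatives on compact sets. For a function $F$, put
\[
m(v)=\log\sup_{B(v,r_1)}|F|,\qquad
\beta(v)=\log\sup_{B(v,r_2)}|F|-m(v).
\]
Then
\begin{equation}\label{eq:step}
m(v')\le m(v)+\beta(v)\qquad\text{whenever }|v-v'|\le r_2-r_1 .
\end{equation}

Let $\mathcal{X}$ be the space of real solutions of $\Delta F+F=0$ in $\R^2$
with $m(0)=0$, with the topology of locally smooth convergence. The plane acts
continuously on $\mathcal{X}$ by $F\mapsto e^{-m(v)}F(\cdot+v)$. We call a random
element of $\mathcal{X}$ {\em stationary} if its law is invariant under this
action.

\begin{lemma}\label{lem:limit}
Every subsequence of $F_j$ has a further subsequence that converges in
distribution, locally smoothly, to a stationary $F\in\mathcal{X}$ with
$\E\beta(0)<\infty$.
\end{lemma}

We call such an $F$ a {\em local limit}.

\begin{proof}
Work in the chart. By Poincar\'e's formula of integral geometry, the integral
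over $x$ of the number of points at which $\partial B(x,r)$ meets a curve equals
$4r$ times the length of that curve. Take $r=r_0/\lambda_j$ and apply
lemma~\ref{lem:RF} on the discs $B(x,r)$. For each fixed $v$, and large $j$, we
obtain
\[
\E\beta_{F_j}(v)\le C\big(1+\length(f_j)/\lambda_j\big)\le C .
\]
By \eqref{eq:step}, $\log\sup_{B_R}|F_j|$ is at most the sum of $\beta_{F_j}$
over a finite set depending only on $R$. So it is bounded in probability, and
elliptic estimates give tightness. Every limit lies in $\mathcal{X}$, and
$\E\beta(0)<\infty$ by Fatou's lemma.

Up to a positive factor and a dilation tending to the identity, $F_j(\cdot+v)$
is the magnification at $X+e^{-\sigma(X)}v/\lambda_j$. The law of this point is
within $o(1)$ of the law of $X$ in total variation. Hence the limit is
stationary.
\end{proof}

\subsection{The growth vector}

\begin{lemma}\label{lem:growth}
Let $F\in\mathcal{X}$ be stationary and ergodic, with $\E\beta(0)<\infty$. Then
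there is a deterministic $a\in\R^2$ such that, almost surely,
\[
\log|F(v)|\le a\cdot v+o(|v|)\qquad\text{as }|v|\to\infty .
\]
\end{lemma}

\begin{proof}
Let $u=m*\theta$, where $\theta$ is a smooth probability density supported in
the disc of radius $\min(r_1/2,\,r_2-r_1)$. We have
\[
\nabla u(v)=\int\big(m(v-w)-m(v)\big)\nabla\theta(w)\,dw .
\]
This is a stationary ergodic field, and it is integrable by \eqref{eq:step}.
Put $a=\E\nabla u(0)$ and $b=1+\E|\nabla u(0)|$. Since
$|F|\le e^{u(v)}$ on $B(v,r_1/2)$, elliptic estimates give
\begin{equation}\label{eq:cauchy}
|F|+|\nabla F|\le Ce^{u}.
\end{equation}

Fix a unit vector $e$. By Birkhoff's theorem, $u(te)/t$ converges almost surely
as $t\to\infty$, to a limit with mean $a\cdot e$. For every $w$, the difference
$u(te+w)-u(te)$ is stationary in $t$, and so it is $o(t)$ in probability. Hence
the limit is invariant under all translations, and
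\begin{equation}\label{eq:ray}
u(te)=t\,a\cdot e+o(t)\qquad\text{almost surely}.
\end{equation}

To make this bound uniform in the direction, fix $0<\delta<1/10$ and a finite
$\delta$-net $\{e_i\}$ of the unit circle. The multiparameter ergodic theorem
applies to dilates of rectangles with a corner at the origin. By inclusion and
exclusion it applies to dilates of any fixed square with sides parallel to the
axes. So, almost surely, for all large $R$ and all $i$,
\[
\int_{B(Re_i,4\delta R)}|\nabla u|\le64\,b\,\delta^2R^2 .
\]
Consequently there is a circle centred at $Re_i$, of radius between $2\delta R$
and $4\delta R$, along which $u$ varies by at most $32\,b\,\delta R$. This circle
meets the ray through $e_i$. By \eqref{eq:ray}, for large $R$ we have
$u\le R\,a\cdot e_i+Cb\delta R$ on the whole circle.

Let $|v|=R$, and choose $i$ with $|v-Re_i|\le\delta R$. Green's formula, with the
fundamental solution $\frac14Y_0(|\cdot-v|)$ of $\Delta+1$, expresses $F(v)$
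through $F$ and $\nabla F$ on the circle. The Bessel function $Y_0$ and its
derivative are bounded on $[1,\infty)$. Therefore \eqref{eq:cauchy} gives
\[
\log|F(v)|\le a\cdot v+Cb\delta R+O(\log R).
\]
We conclude by letting $\delta\to0$ along a sequence.
\end{proof}

\subsection{The dichotomy}

Let $\mathcal{P}\subset\mathcal{X}$ be the set of those $F$ whose nodal line is
a union of parallel straight lines. Such an $F$ is nonsingular.

\begin{theorem}\label{thm:dich}
Let $F$ and $a$ be as in lemma~\ref{lem:growth}. If $a=0$, the expected length
of $Z_F$ per unit area is at most $1/2$. If $a\ne0$, then $F\in\mathcal{P}$
almost surely.

Consequently, every local limit satisfies
\begin{equation}\label{eq:dich}
\E\big[\len(Z_F\cap\overline{B_1})\,\mathbf{1}_{F\notin\mathcal{P}}\big]
\le\frac{\pi}{2}.
\end{equation}
\end{theorem}

\begin{proof}
For a unit vector $e$, put
\begin{equation}\label{eq:h}
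\Sigma_a=\{\xi\in\R^2:\ |\xi|^2=1+|a|^2,\ a\cdot\xi=0\},\qquad
h_a(e)=\max_{\xi\in\Sigma_a}|\xi\cdot e| .
\end{equation}
By lemma~\ref{lem:growth} and lemma~\ref{lem:type} of the appendix, the function
$G(t)=e^{-t\,a\cdot e}F(te)$ is almost surely entire, with
\[
\log|G(\zeta)|\le h_a(e)|\operatorname{Im}\zeta|+o(|\zeta|).
\]
Since $Z_F$ has zero area, stationarity gives $G(0)\ne0$ almost surely. Let
$n(t)$ be the number of zeros of $G$ in $[-t,t]$. By Jensen's formula,
\[
\int_0^r\frac{n(t)}{t}\,dt\le\frac{2}{\pi}h_a(e)\,r+o(r).
\]
By Birkhoff's theorem, $n(t)/2t$ converges almost surely. The limit is therefore
at most $h_a(e)/\pi$, and its mean is the expected number of zeros of $F$ on a
unit segment parallel to $e$. By stationarity and the area formula, this says
that
\begin{equation}\label{eq:dir}
\E\int_{Z_F\cap[0,1]^2}|\mathbf{n}\cdot e|\,d\ell\le\frac{h_a(e)}{\pi},
\end{equation}
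where $\mathbf{n}$ is the unit normal to $Z_F$.

If $a=0$, then $h_a\equiv1$. Averaging \eqref{eq:dir} over $e$ turns
$|\mathbf{n}\cdot e|$ into $2/\pi$, which gives the bound $1/2$.

If $a\ne0$, take $e=a/|a|$, so that $h_a(e)=0$. By \eqref{eq:dir} and
stationarity, almost surely every nodal arc is parallel to $a$. Then no two arcs
cross, there are no singular points, and $F\in\mathcal{P}$.

For \eqref{eq:dich}, decompose the law of the local limit into ergodic
components. Almost all of them have $\E\beta(0)<\infty$.
\end{proof}

\subsection{Sequences of minimal length}

We can now describe the asymptotic case of equality in theorem~\ref{thm:lower}.

\begin{proposition}\label{prop:rigid}
If $M$ is closed and $\length(f_j)=(1/\pi+o(1))\lambda_j|M|$, then every local
limit is almost surely a plane wave.
\end{proposition}

\begin{proof}
Let $\varphi_j=\sin\min(\lambda_j\dist(\cdot,Z_{f_j}),\pi/2)$. The ground state
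representation in each nodal domain, together with \eqref{eq:defect} and
\eqref{eq:chain}, gives
\[
\lambda_j^{-2}\int_Mf_j^2\,|\nabla(\varphi_j/f_j)|^2
\le\int_M\big(\lambda_j^{-2}|\nabla\varphi_j|^2-\varphi_j^2\big)\longrightarrow0 .
\]
Let $\Phi_j$ be $\varphi_j$ in the magnified coordinates. Then
$\E\int_{B_R}F_j^2|\nabla(\Phi_j/F_j)|^2\to0$ for every $R$. By Skorokhod's
theorem, and after passing to a subsequence, we may assume that these integrals
tend to zero and that $F_j\to F$, almost surely.

Since $F$ changes sign near each of its zeros, $Z_{F_j}\to Z_F$ locally in the
Hausdorff sense. So $\Phi_j$ converges locally uniformly to
$\Phi=\sin\min(\dist(\cdot,Z_F),\pi/2)$, and $\Phi/F$ is locally constant off
$Z_F$. The proof of lemma~\ref{lem:equal} and analyticity show that $F$ is a
plane wave.
\end{proof}

\section{The number of nodal components}\label{sec:count}

We keep the assumptions of section~\ref{sec:limits}.

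\subsection{Two continuity properties}

\begin{lemma}\label{lem:cont}
Let $F_j\to F\in\mathcal{X}$ locally smoothly.
\begin{enumerate}
\item If $s_j\to1$, then
$\limsup\len(Z_{F_j}\cap B_{s_j})\le\len(Z_F\cap\overline{B_1})$.
\item If $F\in\mathcal{P}$ and $R$ is fixed, then for large $j$ no nodal domain
of $F_j$ is contained in $B_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Away from the singular points of $F$, part (1) follows from the implicit
function theorem. Let $p$ be a singular point of order $m_p$. Choose two
independent directions $e$ with $\partial_e^{m_p}F(p)\ne0$. For small $\epsilon$
and large $j$, Rolle's theorem shows that $F_j$ has at most $m_p$ zeros on each
segment in $B(p,\epsilon)$ with one of these directions. Hence
$\len(Z_{F_j}\cap B(p,\epsilon))\le C_p\,\epsilon$, and (1) follows.

For part (2), let the lines of $Z_F$ be parallel to $e$. Suppose that $F_j$ has
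a nodal domain in $B_R$ for infinitely many $j$. At a point of its closure that
is extreme in the direction $e$, we have $F_j=\partial_{e^\perp}F_j=0$. In the
limit we obtain a point of $Z_F$ where $\partial_{e^\perp}F=0$. But
$\partial_eF=0$ on $Z_F$, so this point is singular, a contradiction.
\end{proof}

\subsection{Small nodal domains}

Fix $R\ge1$, and call a nodal domain {\em small} if its diameter is at most
$R/\lambda$. By the Faber--Krahn inequality, such a domain has area at least
$(\pi j_0^2-o(1))/\lambda^2$. Its {\em outer boundary} is the boundary of the set
obtained from its closure by filling in the holes, in a chart containing it. By
the isoperimetric inequality, the outer boundary has length at least
$(2\pi j_0-o(1))/\lambda$. The error terms are uniform, since the metric is
nearly Euclidean at this scale.

\begin{proposition}\label{prop:small}
Let $\mathcal{D}_j$ be a family of small nodal domains of $f_j$ whose outer
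boundaries are pairwise disjoint. Then
\[
\limsup_{j\to\infty}\frac{\#\mathcal{D}_j}{\lambda_j^2}\le\frac{|M|}{4\pi j_0}.
\]
\end{proposition}

\begin{proof}
Let $Q$ be an admissible disc. Let $n_j$ be the number of domains of
$\mathcal{D}_j$ that lie in $Q$ at distance more than $2/\lambda_j$ from
$\partial Q$. We claim that
\begin{equation}\label{eq:claim}
\limsup\frac{n_j}{\lambda_j^2}\le\frac{|Q|}{4\pi j_0}.
\end{equation}
Pass to a subsequence along which the upper limit is attained and the
magnifications converge to a local limit $F$.

Fix $0<p<2\pi j_0$. On the outer boundary of each of the $n_j$ domains, put the
multiple of arclength that has mass $p/\lambda_j$. Let $\nu_j$ be the sum of
these measures. The curves are disjoint and, for large $j$, longer than
$p/\lambda_j$. So $\nu_j$ is at most arclength on $Z_{f_j}$. Consider the random
variable
\[
W_j=\lambda_j\,\nu_j\big(B(X,1/\lambda_j)\big),
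\]
where $B$ is a geodesic disc. By Fubini's theorem,
\begin{equation}\label{eq:EW}
\E W_j=(\pi+o(1))\,\frac{p\,n_j}{\lambda_j^2|Q|}.
\end{equation}

Every domain that contributes to $W_j$ lies in $B(X,(R+1)/\lambda_j)$. By the
lower bound for the area, $W_j\le C(R)$. Moreover, $W_j=0$ unless $F_j$ has a
nodal domain in $B_{R+2}$, and in all cases
\[
W_j\le(1+o(1))\len(Z_{F_j}\cap B_{1+o(1)}).
\]
By Skorokhod's theorem we may assume that $F_j\to F$ almost surely. Then
lemma~\ref{lem:cont} gives
\[
\limsup W_j\le\len(Z_F\cap\overline{B_1})\,\mathbf{1}_{F\notin\mathcal{P}} .
\]
As the $W_j$ are uniformly bounded, Fatou's lemma and \eqref{eq:dich} yield
$\limsup\E W_j\le\pi/2$. Comparing with \eqref{eq:EW} and letting
$p\to2\pi j_0$, we obtain \eqref{eq:claim}.

By Vitali's theorem, finitely many disjoint admissible discs cover $M$ up to a
set of area $\epsilon$. The domains not counted in any of these discs lie in a
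set of area $\epsilon+o(1)$, so there are at most $C(\epsilon+o(1))\lambda_j^2$
of them. We add \eqref{eq:claim} over the discs and let $\epsilon\to0$.
\end{proof}

\subsection{Concluding the proof of theorem \ref{thm:count}}

\begin{proof}
By Weyl's law, $k\sim\lambda_k^2|M|/4\pi$. So proposition~\ref{prop:small} bounds
the size of its families by $(1/j_0+o(1))k$, for each fixed $R$.

Let $M$ be closed. By \eqref{eq:yau}, at most $Ck/R$ components of $Z_{f_k}$
have length greater than $R/2\lambda_k$. Let $\Gamma$ be any other component. It
lies in a chart and contains a cycle, so its complement in the chart has a
bounded component, which is simply connected. The nodal domain adjacent to
$\Gamma$ inside this component is small, and its outer boundary is contained in
$\Gamma$. Distinct $\Gamma$ give disjoint outer boundaries. Hence the number of
components is at most $(1/j_0+C/R+o(1))k$. Letting $R\to\infty$ proves part (1).

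If $f_k$ is nonsingular, its nodal line is a union of disjoint circles. Each
circle removed from $M$ increases the number of components of the complement by
at most one. So part (2) for closed $M$ follows from part (1).

Finally, let $M$ be planar. A nodal domain that is not small has a boundary of
length at least $R/\lambda_k$. The boundaries of all nodal domains have total
length at most $2\length(f_k)+\len(\partial M)$, so there are at most $Ck/R$ such
domains. The small domains that touch $\partial M$ lie in a set of area
$O(R/\lambda_k)$, so there are $o(k)$ of them. The outer boundaries of the
remaining small domains are distinct components of the nonsingular curve
$Z_{f_k}$, and are therefore disjoint. We apply proposition~\ref{prop:small} and
let $R\to\infty$.
\end{proof}

\appendix

\section{Analytic continuation of a growing wave}\label{sec:app}

Recall the set $\Sigma_a$ and the function $h_a$ defined in \eqref{eq:h}. The
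following lemma is of Paley--Wiener type.

\begin{lemma}\label{lem:type}
Let $\Delta F+F=0$ in $\R^2$, and suppose that
$|F(v)|\le C_\epsilon e^{a\cdot v+\epsilon|v|}$ for every $\epsilon>0$. Let $e$
be a unit vector. Then $t\mapsto e^{-t\,a\cdot e}F(te)$ extends to an entire
function $G$, and for every $\epsilon>0$
\[
|G(\zeta)|\le C'_\epsilon\exp\big(h_a(e)|\operatorname{Im}\zeta|
+\epsilon|\zeta|\big).
\]
\end{lemma}

\begin{proof}
Put $H(v)=e^{-a\cdot v}F(v)$. By elliptic estimates, $H$ and each of its
derivatives are $O(e^{\epsilon|v|})$ for every $\epsilon>0$. With $D=-i\nabla$,
the equation for $F$ becomes $(D\cdot D-1-|a|^2-2i\,a\cdot D)H=0$. Multiplying by
the conjugate symbol, we get $P(D)H=0$, where
\[
P(\xi)=(\xi\cdot\xi-1-|a|^2)^2+4(a\cdot\xi)^2 .
\]
On $\R^2$ this polynomial is nonnegative, grows like $|\xi|^4$, and vanishes
exactly on $\Sigma_a$.

For $s>0$ and $z\in\mathbb{C}^2$, let
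\[
p_s(z)=\frac1{(2\pi)^2}\int_{\R^2}e^{i\xi\cdot z-sP(\xi)}\,d\xi .
\]
This is the heat kernel of the elliptic operator $P(D)$. It is entire, and for
bounded $\operatorname{Im}z$ it decays faster than any exponential, by the shift
of contour performed below. We have $\partial_s(p_s*H)=-p_s*P(D)H=0$, and
$p_s*H\to H$ as $s\to0$. So $H=p_s*H$ for all $s>0$. It follows that
\begin{equation}\label{eq:ext}
G(\zeta)=\int_{\R^2}p_s(\zeta e-v)H(v)\,dv
\end{equation}
is the required entire extension, and that it does not depend on $s$.

Fix $\epsilon>0$ and write $h=h_a(e)$. The closed set
$\{|\xi\cdot e|\ge h+\epsilon\}$ avoids $\Sigma_a$. Hence there is $A>0$ such
that
\[
|\xi\cdot e|\le h+\epsilon+\tfrac12AP(\xi)\qquad\text{for all }\xi\in\R^2 .
\]
For real $\eta$ with $|\eta|\le\delta\le1$, we have
$|P(\xi+i\eta)-P(\xi)|\le C\delta(1+P(\xi))$. So, for small $\delta$,
\[
\operatorname{Re}P(\xi+i\eta)\ge\tfrac12P(\xi)-C\delta .
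\]
Fix such a $\delta\le\epsilon$ with $CA\delta\le\epsilon$.

Let $\zeta=t+i\tau$, and take $s=A(1+|\tau|)$. In the integral for
$p_s(\zeta e-v)$, move the contour to $\R^2+i\eta$, where $\eta$ has length
$\delta$ and the direction of $te-v$. The real part of the exponent is then at
most
\begin{multline*}
-\delta|te-v|+|\tau||\xi\cdot e|-s\big(\tfrac12P(\xi)-C\delta\big)\\
\le-\delta|te-v|+(h+2\epsilon)|\tau|+\epsilon-\tfrac12AP(\xi).
\end{multline*}
Thus $|p_s(\zeta e-v)|\le C_\epsilon\exp((h+2\epsilon)|\tau|-\delta|te-v|)$.
Substituting this and $|H(v)|\le C_\epsilon e^{\delta|v|/2}$ into \eqref{eq:ext},
we obtain $|G(\zeta)|\le C_\epsilon\exp((h+2\epsilon)|\tau|+\epsilon|t|)$. Since
$\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
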